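\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\Jac}{J}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Endo}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nalt}{N_{\rm alt}}

\allowdisplaybreaks

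\begin{document}

\title[Speciality modulo the center]{Every Malcev algebra is special modulo its center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in characteristic zero, the quotient of any Malcev algebra by its center embeds into the commutator algebra of an alternative algebra. So do the square of any Malcev algebra and any nilpotent Malcev algebra of class at most six. An example of class seven shows that the center cannot be ignored and that this bound is exact.
\end{abstract}
\maketitle

\section{Introduction}
\begin{center}
\emph{All vector spaces and algebras are taken over a field $k$ of characteristic zero}
\end{center}

The units of an associative algebra form a group, and by the Poincar\'e-Birkhoff-Witt Theorem every Lie algebra can be realized by commutators in such an algebra. The octonions suggest a wider picture. An algebra $A$ is \emph{alternative} if its associator $(x,y,z):=(xy)z-x(yz)$ is an alternating function. Its units then form a Moufang loop, and its commutator algebra $A^-$ is a \emph{Malcev algebra}, that is, it satisfies
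\[
[a,a]=0\quad\text{and}\quad \Jac(a,b,[a,c])=[\Jac(a,b,c),a]
\]
with $\Jac(a,b,c):=[[a,b],c]+[[b,c],a]+[[c,a],b]$. The subalgebras of the algebras $A^-$ are called \emph{special}. The basic non-Lie example is the simple algebra $\M$ of traceless octonions. Malcev found the identities above in the tangent algebras of analytic Moufang loops, and the problem of deciding whether all Malcev algebras are special goes back to his paper of 1955 \cite{M55}.

Speciality has been established under several restrictions. Filippov \cite{F83} proved it for semiprime algebras and for the squares of the algebras that satisfy a certain identity of $\M$ of degree five. Sverchkov \cite{Sv88} proved it for the variety generated by $\M$, Pchelintsev \cite{P03} for metabelian algebras, Shestakov and Zhukavets \cite{SZ06} for superalgebras on one odd generator, and Kornev \cite{K14} for the free algebra of rank three. Some algebras of low dimension are treated in \cite{BHPTU}. A negative answer to the general problem has been announced by Buchnev, Filippov, Shestakov and Sverchkov \cite{BFSS}; we do not know of a published account of their example.

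P\'erez-Izquierdo and Shestakov \cite{PS04} obtained a result valid for all Malcev algebras by asking less of the envelope. They embedded any Malcev algebra $\m$ into the set
\[
\Nalt(U(\m)):=\{a\in U(\m)\mid (a,x,y)=-(x,a,y)=(x,y,a)\text{ for all }x,y\in U(\m)\}
\]
of a universal enveloping algebra $U(\m)$. This algebra is a non-associative Hopf algebra, and for $\m=\M$ it is remarkably rigid \cite{PS15}, but in general it is not alternative. Its largest alternative quotient $A(\m)$ is the \emph{universal alternative envelope} of $\m$, and $\m$ is special exactly when the natural map $\m\to A(\m)$ is injective. Behind Malcev's problem there is thus a structural question that no single counterexample settles: how much of an arbitrary Malcev algebra is lost in $A(\m)$?

We will show that at most a part of the center $Z(\m):=\{a\in\m\mid[a,\m]=0\}$ is lost:
\begin{center}
\emph{for any Malcev algebra $\m$, the algebra $\m/Z(\m)$ is special.}
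\end{center}
More precisely, the kernel of $\m\to A(\m)$ lies in a central ideal $\z(\m)$ spanned by the values of explicit polynomials of degrees seven and eight (Theorem~\ref{thm:main}). No finiteness condition and no additional identity is assumed. It follows that centerless algebras, perfect algebras, the squares $[\m,\m]$ of all Malcev algebras and nilpotent algebras of class at most six are special (Theorem~\ref{thm:classes}).

The guiding idea, which comes from Filippov \cite{F83}, is to imitate the bilinear form of $\M$ by a form whose values are operators. In an arbitrary Malcev algebra this form is not well defined. Our main step (Sections~\ref{sec:identities} and~\ref{sec:centrality}) is to prove that all its defects are central as soon as one argument is a Jacobian. In Section~\ref{sec:alternativity} we show that $A(\m)$ is defined by quadratic relations each of which contains a Jacobian, so that this partial form suffices to construct the embedding in Section~\ref{sec:speciality}. The last section contains a non-special algebra of class seven. It is included to show that our results are sharp, and we claim no priority for the existence of non-special algebras.

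\section{Identities}\label{sec:identities}
In this section and the next only the Malcev product occurs, so we write $xy$ for $[x,y]$ and we put $\rho_xy:=xy$. Throughout the paper
\[
\n:=[\m,\m]\quad\text{and}\quad \jj:=\operatorname{span}\{\Jac(a,b,c)\mid a,b,c\in\m\}.
\]
Sagle \cite{S61} proved that $\rho_{xy}+[\rho_x,\rho_y]$ is a derivation and that
\begin{equation}\label{eq:sagle}
2w\Jac(x,y,z)=\Jac(yz,w,x)+\Jac(zx,w,y)+\Jac(xy,w,z).
\end{equation}
In particular $\jj$ is an ideal, contained in $\n$. Consider the operators
\[
\sigma(x,y):=\rho_x\rho_y+\rho_y\rho_x,\qquad T(x,y):=-\tfrac13\big(2\rho_{xy}+[\rho_x,\rho_y]\big).
\]
Up to a scalar, $T(x,y)z$ is the triple product of Loos \cite{L66}. Since $3T(x,y)z=\sigma(x,z)y-\sigma(y,z)x$, we have
\begin{equation}\label{eq:bianchi}
T(x,y)z+T(y,z)x+T(z,x)y=0.
\end{equation}
For a multilinear operation $f$ on $\m$ and $c\in\m$ put
\[
(\nabla_cf)(y_1,\dots,y_n):=c\,f(y_1,\dots,y_n)-\sum_i f(y_1,\dots,cy_i,\dots,y_n).
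\]
We apply $\nabla_c$ to homogeneous polynomials through their linearizations. It obeys the Leibniz rule with respect to the composition of operations, and it sends the product $xy$ to $-\Jac(c,x,y)$. We call $f$ \emph{invariant} if $\nabla_cf=0$ for all $c$. The Malcev identity says precisely that $x(xy)$ is invariant. Hence every operation composed of $\sigma$ and $T$ is invariant.

An anticommutative algebra is \emph{metric} if it carries a nondegenerate symmetric bilinear form for which $\la xy,z\ra$ is alternating. The operator $[\rho_c,\rho_x^2]-\sigma(cx,x)$ is then self-adjoint, so the Malcev identity becomes equivalent to
\begin{equation}\label{eq:metric}
\la (cx)y+x(cy),xy\ra=0.
\end{equation}
Moreover, $T(x,y)$ is skew-adjoint and, as for a curvature tensor, \eqref{eq:bianchi} implies
\begin{equation}\label{eq:pairs}
\la T(x,y)z,w\ra=\la T(z,w)x,y\ra.
\end{equation}
Any Malcev algebra $\m$ lies in a metric one, namely $\m\oplus\m^*$ with $(x\xi)(y):=-\xi(xy)$, $\m^*\m^*=0$ and the canonical form (cf.\ \cite{B97}). Indeed, only the terms of \eqref{eq:metric} that are linear in $\m^*$ have to be examined. Those coming from $x$ or $y$ vanish by the Malcev identity, and the one coming from $c$ vanishes because $\Jac(x,y,xy)=0$. If $\m$ is a Lie algebra then so is $\m\oplus\m^*$.

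Let $P_n$ be the space of multilinear elements of degree $n$ of the free Malcev algebra. We identify $f\in P_n$ with the form $\la f(y_1,\dots,y_n),y_{n+1}\ra$ on metric Malcev algebras. Any argument of this form can be moved to the last place, so $P_n$ is a module for the symmetric group $S_{n+1}$. The identities of Lie algebras form a submodule, and so do those of any metric algebra. We write $\Alt f$ for the alternating sum of $f$ over $S_n$.

We take for $\M$ the traceless octonions with their standard form and with half the commutator as product. Thus $x(xy)=\la x,y\ra x-\la x,x\ra y$ and
\[
T(x,y)z=\la y,z\ra x-\la x,z\ra y\quad\text{in }\M,\qquad T(x,y)=-\rho_{xy}\quad\text{in Lie algebras.}
\]
We will use the orthonormal vectors $e_1,e_2,e_3=e_1e_2,e_4,e_5=e_1e_4$ of a standard basis of $\M$. In any Malcev algebra define an operator $\varphi(x,y,z)$ by
\[
2\varphi(x,y,z)t:=T(x,y)(zt)-T(x,t)(yz)-T(y,t)(zx).
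\]
Substituting the values of $T$ we get
\begin{align}
\varphi(x,y,z)&=\la xy,z\ra\Id&&\text{in }\M,\label{eq:phiM}\\
\varphi(x,y,z)&=-\tfrac12(\rho_{xy}\rho_z+\rho_{yz}\rho_x+\rho_{zx}\rho_y)\label{eq:phiLie}\\
&=-\tfrac14\big(\sigma(xy,z)+\sigma(yz,x)+\sigma(zx,y)\big)&&\text{in Lie algebras.}\notag
\end{align}

\begin{lemma}\label{lem:skew}
For $n=4,5$ the alternating elements of $P_n$ are the multiples of $\Alt(\rho_{y_1}\cdots\rho_{y_{n-1}}y_n)$. Neither $\Alt(\varphi(y_1,y_2,y_3)y_4)$ nor $\Alt(\varphi(y_3,y_4,y_5)(y_1y_2))$ vanishes on $\M$.
\end{lemma}
\begin{proof}
A monomial that contains $(y_1y_2)(y_3y_4)$ has zero alternating sum. So does $(y_1y_2)((y_3y_4)y_5)$: put $w=y_1y_2$ in \eqref{eq:sagle} and observe that $\Alt\Jac(y_4y_5,y_1y_2,y_3)=0$. This proves the first assertion. The only triples among $e_1,\dots,e_5$ on which $\la xy,z\ra$ is nonzero are $\{e_1,e_2,e_3\}$ and $\{e_1,e_4,e_5\}$, and $e_2e_3=e_4e_5=e_1$. At $y_i=e_i$ the two polynomials therefore take the values $6e_4$ and $24e_1$.
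\end{proof}

Kornev \cite{K14} proved that the free Malcev algebra of rank three is a subdirect product of the free Lie algebra and the free algebra of the variety generated by $\M$. In other words, an identity in three variables that holds in Lie algebras and in $\M$ holds in all Malcev algebras. We only need the following consequence.

\begin{lemma}\label{lem:check}
For $n=4,5$, an element of $P_n$ that vanishes on all Lie algebras and on $\M$ is zero.
\end{lemma}
\begin{proof}
These elements form an $S_{n+1}$-module. By Kornev's theorem its restriction to $S_n$ has no constituent with at most three rows, and by Lemma~\ref{lem:skew} it has no constituent $(1^n)$. Only the constituent $(2,1^3)$ for $n=5$ remains. By the branching rule, no irreducible $S_6$-module restricts to a multiple of $(2,1^3)$.
\end{proof}

Let $\psi(c,x,y,z)t$ be the result of applying $-\nabla_c$ to the operation $\varphi(x,y,z)t$.

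\begin{lemma}\label{lem:basic}
In any Malcev algebra:
\begin{enumerate}
\item[1)] $\varphi(x,y,z)$ and $\psi(c,x,y,z)$ are alternating functions, and in the metric case $\varphi(x,y,z)$ is self-adjoint;
\item[2)] $T(z,t)(xy)=\varphi(x,y,t)z-\varphi(x,y,z)t$;
\item[3)] $T(z,t)\Jac(c,x,y)=\psi(c,x,y,t)z-\psi(c,x,y,z)t$;
\item[4)] $4\varphi(x,y,xy)=\sigma(\rho_y^2x,x)+\sigma(\rho_x^2y,y)-2T(x,y)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All these statements are equalities in $P_4$ or $P_5$, so by Lemma~\ref{lem:check} we only have to check them in Lie algebras and in $\M$. In the first case $\psi=0$ and in the second $\psi(c,x,y,z)=\la\Jac(c,x,y),z\ra\Id$. Parts 1), 2) and 3) now follow from \eqref{eq:phiM} and \eqref{eq:phiLie}. In Lie algebras 4) is \eqref{eq:phiLie} with $z=xy$. Both sides of 4) are multiplied by the square of the determinant under a linear change of $x,y$. So in $\M$, after extending scalars and by density, we may take $x,y$ orthonormal. If $\pi$ is the orthogonal projection onto their span, 4) reads $4\Id=(4\Id-2\pi)+2\pi$.
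\end{proof}

Let $\HH\subseteq P_5$ be the $S_6$-module of the identities of $\M$. By \eqref{eq:phiM} it contains $[\rho_a,\varphi(x,y,z)]t$ and $h(x,y,z,w)t$, where
\[
h(x,y,z,w):=\varphi(x,y,zw)-\varphi(z,w,xy).
\]
In Lie algebras $\varphi(t,x,y)t=(tx)(ty)$, and therefore
\begin{equation}\label{eq:nonzero}
h(t,x,t,y)t=t(\varphi(t,x,y)t)=t((tx)(ty)),
\end{equation}
which is nonzero in the free Lie algebra. To describe $\HH$ consider the form
\[
\Omega(y_1,\dots,y_6):=\sum_{\pi\in S_4}\sgn(\pi)\la T(y_{\pi(1)},y_{\pi(2)})T(y_{\pi(3)},y_{\pi(4)})y_5,y_6\ra.
\]
It is alternating in $y_1,\dots,y_4$ and symmetric in $y_5,y_6$. For $i\neq l$ put
\[
\Omega_{il}(y_1,\dots,y_6):=\sgn(\pi)\,\Omega(y_{\pi(1)},\dots,y_{\pi(6)}),\quad\text{where }\pi(5)=i,\ \pi(6)=l.
\]
Let $E$ be the $S_6$-module spanned by $\eps_1,\dots,\eps_6$ with the single relation $\sum\eps_i=0$.

\begin{lemma}\label{lem:H}
The assignment $\eps_i\wedge\eps_l\mapsto\Omega_{il}$ defines an isomorphism of $S_6$-modules $\sgn\otimes\bigwedge^2E\cong\HH$. All the elements of $\HH$ are invariant. The form $\la h(y_1,y_2,y_3,y_4)y_5,y_6\ra$ corresponds to
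\[
\lambda\,(\eps_1+\eps_2-\eps_3-\eps_4)\wedge(\eps_5-\eps_6)\quad\text{for some }\lambda\neq0.
\]
\end{lemma}
\begin{proof}
We have $\Omega_{il}=-\Omega_{li}$, and \eqref{eq:bianchi} gives $\sum_i\Omega_{il}=0$. It also shows that $\Omega$ vanishes on $\M$. In Lie algebras $\Omega$ is given by four times the standard polynomial in $\rho_{y_1},\dots,\rho_{y_4}$, so $\Omega\ne0$. We thus obtain an embedding of the irreducible ten-dimensional module $\sgn\otimes\bigwedge^2E$ into $\HH$.

By Lemma~\ref{lem:check}, $\HH$ embeds into the multilinear component of degree five of the free Lie algebra. This component is the sum of the $S_5$-modules $(4,1)$, $(3,2)$, $(2,2,1)$, $(3,1,1)$ and $(2,1^3)$, see \cite[Chapter 8]{R93}. The first three are represented by $\rho_x^4y$, $\rho_{xy}^2x$ and $\varphi(x,y,z)(xy)$, which do not vanish on the Lie subalgebra of $\M$ spanned by $e_1,e_2,e_3$. Hence $\dim\HH\le6+4$ and our embedding is onto. The forms $\Omega_{il}$ are invariant because $T$ and the bilinear form are.

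Taking the sign twist into account, the element of $\bigwedge^2E$ that corresponds to $h$ is fixed by $(12)$ and $(34)$, and it changes sign under $(13)(24)$ and $(56)$. The elements fixed by $(12)$ and $(34)$ form the exterior square of the span of $\eps_1+\eps_2-\eps_3-\eps_4$, $\eps_5-\eps_6$ and $\eps_5+\eps_6$. The other two conditions leave only the multiples of the stated element, and $\lambda\ne0$ by \eqref{eq:nonzero}.
\end{proof}

We need one more operator:
\[
G(x,y,a,b,c):=\varphi(x,y,\Jac(a,b,c))-\psi(a,b,c,xy).
\]

\begin{lemma}\label{lem:G}
The function $G$ is alternating in its five arguments, and
\begin{gather}
\varphi(x,y,\Jac(x,y,c))=0,\label{eq:orth}\\
h(x,y,z,w)(ab)+h(z,w,a,b)(xy)+h(a,b,x,y)(zw)=0,\label{eq:C1}\\
h(x,y,z,w)\Jac(a,b,c)=G(x,y,a,b,c)(zw)-G(z,w,a,b,c)(xy).\label{eq:C2}
\end{gather}
\end{lemma}
\begin{proof}
By the Leibniz rule, $-\nabla_c$ sends $\varphi(x,y,zw)$ to $\psi(c,x,y,zw)+\varphi(x,y,\Jac(c,z,w))$. The invariance of $h$ thus means that $G(x,y,c,z,w)=G(z,w,c,x,y)$. This function is alternating in $c,z,w$ and in $c,x,y$, hence in all its arguments.

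In particular $\varphi(x,y,\Jac(c,x,y))-\psi(c,x,y,xy)=0$. The sum of the same two terms also vanishes, since $\varphi(x,y,xy)$ is invariant by part 4) of Lemma~\ref{lem:basic}. This gives \eqref{eq:orth}.

Put $u=xy$ and $v=zw$. Expand $h$ and $G$, and group the terms in pairs by parts 2) and 3) of Lemma~\ref{lem:basic}. The difference between the two sides of \eqref{eq:C1} or \eqref{eq:C2} becomes $T(r,v)u+T(u,r)v+T(v,u)r$, with $r=ab$ or $r=\Jac(a,b,c)$ respectively. It vanishes by \eqref{eq:bianchi}.
\end{proof}

\section{Centrality}\label{sec:centrality}
In the three lemmas of this section $\m$ is a metric Malcev algebra. We study the forms in $\HH$ when one of their arguments is an element $j\in\jj$. Put
\begin{gather*}
\omega_j(y_1,\dots,y_4;y_5):=-\tfrac65\lambda\,\Omega(y_1,\dots,y_5,j),\\
c_i:=(-1)^{5-i}\omega_j(y_1,\dots,\widehat{y_i},\dots,y_5;y_i)\qquad(1\le i\le5).
\end{gather*}
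Thus $c_i=-\frac65\lambda\,\Omega_{i6}(y_1,\dots,y_5,j)$ and $c_1+\dots+c_5=0$.

\begin{lemma}\label{lem:first}
The value at $(y_1,\dots,y_5,j)$ of any form in $\HH$ is a linear combination, with constant coefficients, of $c_1,\dots,c_5$. In particular,
\begin{equation}\label{eq:hc}
\la h(y_1,y_2,y_3,y_4)j,y_5\ra=c_1+c_2-c_3-c_4,\qquad
\la h(j,y_1,y_2,y_3)y_4,y_5\ra=c_5-c_4.
\end{equation}
\end{lemma}
\begin{proof}
Let $r=\Jac(t,a,b)$. Lemma~\ref{lem:basic} and the equality $G(t,x,t,a,b)=0$ give
\begin{align*}
T(y,r)(tx)&=\varphi(t,x,r)y-\varphi(t,x,y)r,\\
T(tx,t)r&=-\psi(t,a,b,tx)t=-\varphi(t,x,r)t.
\end{align*}
By \eqref{eq:pairs}, $\la T(y,r)(tx),t\ra=-\la T(tx,t)r,y\ra=\la\varphi(t,x,r)y,t\ra$. Hence $\la\varphi(t,x,y)r,t\ra=0$, that is, $m:=\varphi(t,x,y)t$ is orthogonal to all the elements $\Jac(t,a,b)$. Since the form $\la\Jac(\cdot,\cdot,\cdot),\cdot\ra$ is alternating, $\Jac(t,m,\m)=0$, which means that $\rho_{tm}=[\rho_t,\rho_m]$. But $\rho_{tm}+[\rho_t,\rho_m]$ is a derivation, so $\Jac(tm,\m,\m)=0$. Therefore $tm$ is orthogonal to $\jj$.

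The forms in $\HH$ that vanish on $\m^{\times5}\times\jj$ constitute an $S_5$-submodule. It contains the linearization of $t(\varphi(t,x,y)t)$, which is nonzero by \eqref{eq:nonzero} and symmetric in three variables. Let $W\subseteq E$ be the span of the $\eps_i-\eps_l$ with $i,l\le5$. Then $\bigwedge^2E=\bigwedge^2W\oplus(W\wedge\eps_6)$, and the corresponding summands of $\HH$ are $(3,1,1)$ and $(2,1^3)$. The second has no nonzero vector symmetric in three variables, so our submodule contains the first.

We may therefore compute modulo $\bigwedge^2W$, which proves the first assertion. By Lemma~\ref{lem:H} and the self-adjointness of $h$, the forms in \eqref{eq:hc} correspond to
\[
\lambda(\eps_1+\eps_2-\eps_3-\eps_4)\wedge(\eps_5-\eps_6)\quad\text{and}\quad-\lambda(\eps_6+\eps_1-\eps_2-\eps_3)\wedge(\eps_4-\eps_5).
\]
Since $\eps_i\equiv-\frac15\eps_6$ modulo $W$ for $i\le5$, these elements are congruent to $-\frac65\lambda(\eps_1+\eps_2-\eps_3-\eps_4)\wedge\eps_6$ and $-\frac65\lambda(\eps_5-\eps_4)\wedge\eps_6$.
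\end{proof}

Define
\[
B_t(j;x,y,z):=\omega_j(x,y,z,t;t).
\]
This function is alternating in $x,y,z$ and it vanishes when one of them equals $t$. As particular cases of \eqref{eq:hc} we have
\begin{align}
\la h(t,x,y,z)j,t\ra&=\la h(j,x,t,y)z,t\ra=B_t(j;x,y,z),\label{eq:B1}\\
\la h(t,x,t,y)j,z\ra&=\la h(j,x,y,z)t,t\ra=2B_t(j;x,y,z).\label{eq:B2}
\end{align}
Given $x_1,\dots,x_4\in\m$ and a permutation $(i,l,m,n)$ of $(1,2,3,4)$, write
\[
b_i:=\sgn(i,l,m,n)B_t(x_ij;x_l,x_m,x_n),\quad b_{il}:=\sgn(i,l,m,n)B_t(j;x_ix_l,x_m,x_n).
\]
These scalars do not depend on the omitted indices, and $b_{il}=b_{li}$.

\begin{lemma}\label{lem:B}
The following equalities hold:
\begin{enumerate}
\item[1)] $b_{12}=-b_{34}$ and $2b_{12}=b_3+b_4-b_1-b_2$;
\item[2)] $B_t(\Jac(x,y,c);x,y,z)=0$;
\item[3)] $B_t(\Jac(s,x,y);s,w,sz)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write \eqref{eq:C1} for the pairs $(t,x_1)$, $(x_3,x_4)$, $(j,x_2)$ and take the scalar product with $t$. By \eqref{eq:B1} the result is
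\[
b_2-\la h(j,x_2,x_3,x_4)(tx_1),t\ra-b_{34}=0.
\]
The invariance of $h$ under $\rho_{x_1}$, applied to $\la h(j,x_2,x_3,x_4)t,t\ra$, together with \eqref{eq:B2} gives
\[
\la h(j,x_2,x_3,x_4)(tx_1),t\ra=b_1+b_{12}+b_{13}+b_{14}.
\]
Thus
\begin{equation}\label{eq:b}
b_2-b_1=b_{12}+b_{13}+b_{14}+b_{34},
\end{equation}
and the same holds after any permutation of the indices. Adding to \eqref{eq:b} the equation with $1$ and $2$ interchanged we get $b_{12}+b_{34}=-\sum_{i<l}b_{il}$. The sums $b_{13}+b_{24}$ and $b_{14}+b_{23}$ have this same value, so all three vanish. Now \eqref{eq:b} yields $b_3-b_1=b_{12}+b_{14}$ and $b_4-b_2=b_{12}+b_{23}$, and 1) follows.

By \eqref{eq:B1}, the expression in 2) is $\la h(t,x,y,z)\Jac(x,y,c),t\ra$. It vanishes by \eqref{eq:C2}, since both values of $G$ have a repeated argument.

For 3), put $x_1=t$ in $b_{12}=-b_{34}$ to get
\begin{equation}\label{eq:tx}
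B_t(j;tx_2,x_3,x_4)=0.
\end{equation}
By \eqref{eq:B2} and \eqref{eq:C2}, for any $u\in\m$,
\[
2B_t(\Jac(s,x,y);s,w,u)=\la h(t,s,t,w)\Jac(s,x,y),u\ra=-\la G(t,w,s,x,y)(ts),u\ra.
\]
The last expression is symmetric in $s$ and $t$. Hence $B_t(\Jac(s,x,y);s,w,sz)=B_s(\Jac(t,x,y);t,w,sz)$, which is zero by \eqref{eq:tx}.
\end{proof}

\begin{lemma}\label{lem:second}
$B_t(\jj;\n,\m,\m)=0$ for all $t\in\m$.
\end{lemma}
\begin{proof}
Fix $t$. We have to prove that the multilinear function
\[
F(x_1,\dots,x_7):=B_t(\Jac(x_5,x_6,x_7);x_1x_2,x_3,x_4)
\]
is zero. We will first determine how the sum of all the transpositions of $S_7$ acts on it.

For elements $y_1,\dots,y_6$ and a permutation $(i_1,\dots,i_6)$ of their indices put
\[
\Lambda\{i_1,i_2,i_3\}:=\sgn(i_1,\dots,i_6)B_t(\Jac(y_{i_4},y_{i_5},y_{i_6});y_{i_1},y_{i_2},y_{i_3}).
\]
The linearization of part 2) of Lemma~\ref{lem:B} reads $\Lambda\{1,2,3\}-\Lambda\{4,2,3\}=\Lambda\{1,5,3\}-\Lambda\{4,5,3\}$, and likewise for other indices. So $\Lambda(\{i\}\cup p)-\Lambda(\{l\}\cup p)$ does not depend on the pair $p$, and there are scalars $g_i$ with $\Lambda(X)=\sum_{i\in X}g_i$ for all triples $X$.

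Now take $x_1,\dots,x_7$. In the rest of this proof $u,v,w$ denote two-element subsets of $\{1,\dots,7\}$. Given $w=\{w_1,w_2\}$, choose an even permutation $(w_1,w_2,r_1,\dots,r_5)$ and apply the previous paragraph to the sequence $x_{w_1}x_{w_2},x_{r_1},\dots,x_{r_5}$, with its terms labelled by $*,r_1,\dots,r_5$. We obtain a function $\Lambda^w$ and scalars $g^w_i$ that do not depend on the choice. For disjoint $u,v$ let
\begin{equation}\label{eq:additive}
f(u,v):=\Lambda^u(\{*\}\cup v)=g^u_*+\sum_{i\in v}g^u_i.
\end{equation}
For any $\pi\in S_7$ we have
\begin{equation}\label{eq:fF}
f(\pi\{1,2\},\pi\{3,4\})=\sgn(\pi)F(x_{\pi(1)},\dots,x_{\pi(7)}).
\end{equation}
Let $C$ be the complement of $u\cup v$. Suppose first that $u=\{1,2\}$ and $v=\{3,4\}$, and take $j=\Jac(x_5,x_6,x_7)$. Then $b_{12}=f(u,v)$, while \eqref{eq:sagle} gives
\[
2b_i=\sum_{w\subset C}\Lambda^w(\{1,2,3,4\}\setminus\{i\}).
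\]
For instance, the summand for $i=1$ and $w=\{6,7\}$ is $B_t(\Jac(x_6x_7,x_1,x_5);x_2,x_3,x_4)$. Part 1) of Lemma~\ref{lem:B} now says that $4f(u,v)=\sum_{w\subset C}(g^w_1+g^w_2-g^w_3-g^w_4)$. Permuting the variables we obtain, for all disjoint $u$ and $v$,
\begin{equation}\label{eq:four}
4f(u,v)=\sum_{w\subset C}\big(f(w,u)-f(w,v)\big).
\end{equation}
In particular $f(u,v)=-f(v,u)$.

We add $f(\tau u,\tau v)$ over the $21$ transpositions $\tau$. The five that preserve $u$, $v$ and $C$ contribute $5f(u,v)$. The four that exchange a point of $u$ with a point of $v$ cancel in pairs by skew-symmetry. By \eqref{eq:additive}, the six that exchange a point of $v$ with a point of $C$ contribute $3f(u,v)+\sum_{w\subset C}f(u,w)$. By skew-symmetry, the remaining six contribute $3f(u,v)+\sum_{w\subset C}f(w,v)$. In view of \eqref{eq:four} the total is $11f(u,v)-4f(u,v)=7f(u,v)$. So, by \eqref{eq:fF}, the sum of all the transpositions multiplies $F$ by $-7$.

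This sum acts on an irreducible module as the sum of the contents (column minus row) of the boxes of its diagram. For the partitions
\[
(7),\ (6,1),\ (5,2),\ (5,1^2),\ (4,3),\ (4,2,1),\ (3^2,1),\ (4,1^3)
\]
these scalars are $21,14,9,7,6,3,1,0$, and the conjugate partitions have the opposite ones. Hence $F$ generates a multiple of the module $(3,1^4)$. That module has nonzero vectors symmetric in three variables, so if $F\ne0$ then the symmetrization of $F$ over some three variables is nonzero. Since $F$ is alternating in each of the sets $\{x_1,x_2\}$, $\{x_3,x_4\}$ and $\{x_5,x_6,x_7\}$, one of the three variables must be taken from each set. This contradicts part 3) of Lemma~\ref{lem:B}.
\end{proof}

For an arbitrary Malcev algebra $\m$, let $\z(\m)$ be the span of
\begin{enumerate}
\item[(i)] the elements $h(x,y,z,w)j$ with $x,y,z,w\in\m$ and $j\in\jj$, and
\item[(ii)] the values of the polynomials in $\HH$ when one argument lies in $\jj$ and another lies in $\n$.
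\end{enumerate}
Writing the arguments in $\jj$ and $\n$ as Jacobians and products, we see that $\z(\m)$ is spanned by all the values of certain fixed multilinear polynomials of degrees seven and eight.

\begin{theorem}\label{thm:central}
For any Malcev algebra $\m$ we have $\z(\m)\subseteq Z(\m)$ and $\z([\m,\m])=0$.
\end{theorem}
\begin{proof}
We may assume that $\m$ is metric. Then $Z(\m)$ is the orthogonal complement of $\n$. By Lemma~\ref{lem:second}, $\omega_j(u,y,z,t;s)$ is skew-symmetric in $t,s$ whenever $u\in\n$. In other words, if $y_m\in\n$ then the four scalars $c_i$ with $i\ne m$ coincide. For $y_5\in\n$, \eqref{eq:hc} now gives $\la h(y_1,y_2,y_3,y_4)j,y_5\ra=0$, so the elements (i) are central.

If two of $y_1,\dots,y_5$ lie in $\n$ then all the $c_i$ coincide, and they vanish because their sum does. By Lemma~\ref{lem:first} and the $S_6$-stability of $\HH$, any form in $\HH$ vanishes when one argument lies in $\jj$ and two others lie in $\n$. This shows both that the elements (ii) are central and that $\z(\n)=0$.
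\end{proof}

\section{Alternativity}\label{sec:alternativity}
From now on the Malcev product is written $[a,b]$, and $x\circ y:=xy+yx$. We recall from \cite{PS04} that $U(\m)$ is a unital algebra generated by $\m\subseteq\Nalt(U(\m))$, that it is universal for the homomorphisms of $\m$ into algebras $\Nalt(A)$, and that the filtration by the length of products has $\gr U(\m)=S(\m)$, the symmetric algebra.

In any algebra $A$, for $a,b,c\in\Nalt(A)$ and $x\in A$, the definition of $\Nalt(A)$ gives $6(a,b,c)=\Jac(a,b,c)$ and the following relations between left and right multiplications:
\begin{gather*}
L_{a\circ x}=L_a\circ L_x,\qquad R_{a\circ x}=R_a\circ R_x,\qquad [L_a,R_b]=[R_a,L_b],\\
[L_a,L_b]=L_{[a,b]}-2[L_a,R_b],\qquad [R_a,R_b]=-R_{[a,b]}-2[L_a,R_b].
\end{gather*}
Hence $\tau_a:=L_a+R_a$, $\ad_a:=L_a-R_a$ and $\kappa_a:=L_a+2R_a$ satisfy
\begin{equation}\label{eq:ops}
[\ad_a,\tau_b]=\tau_{[a,b]},\quad 3[\tau_a,\tau_b]=2\ad_{[a,b]}+[\ad_a,\ad_b],\quad [\kappa_a,L_b]=L_{[a,b]}.
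\end{equation}
In particular $[\tau_a,\tau_b]c=-T(a,b)c$. For $a\in\m$, the operators $\tau_a$ and $\kappa_a$ induce on $\gr U(\m)$ the multiplications by $2a$ and $3a$. So $U(\m)$ is spanned by the elements $\tau_{a_1}\cdots\tau_{a_n}1$, and also by the elements $\kappa_{a_1}\cdots\kappa_{a_n}1$. It follows from the formulas for $L_{a\circ x}$ and $R_{a\circ x}$ that a subspace stable under all $\tau_a$ and $\ad_a$ $(a\in\m)$ is an ideal.

The relations in the next theorem are the ones that Shestakov \cite{Sh00} imposed on $S(\m)$ to obtain a Poisson-Malcev algebra.

\begin{theorem}\label{thm:presentation}
The universal alternative envelope $A(\m)$ is the quotient of $U(\m)$ by the ideal generated by the elements
\begin{equation}\label{eq:R}
[a,b]\circ\Jac(a,b,c)\qquad(a,b,c\in\m).
\end{equation}
\end{theorem}
\begin{proof}
Alternative algebras satisfy the classical identity $[a,b]\circ(a,b,c)=0$, see \cite{ZSSS82}. So we only have to prove that the stated quotient $A$ is alternative. All the operators below act on $A$, and $a,b,c,d\in\m$.

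Let $X(a,b):=[L_a,L_b]^2-L_{[a,b]}^2$. Then
\[
X(a,b)1=-2[R_a,L_b][a,b]=-\tfrac13\Jac(b,[a,b],a)=0.
\]
By \eqref{eq:ops},
\[
[\kappa_c,X(a,b)]=[L_a,L_b]\circ\big([L_{[c,a]},L_b]+[L_a,L_{[c,b]}]\big)-L_{[a,b]}\circ L_{[c,[a,b]]}.
\]
This is the sum of two partial linearizations of $X$ and of $L_{[a,b]\circ\Jac(a,b,c)}=0$. Thus the span of the operators $X(a,b)$ kills $1$ and is stable under commutation with every $\kappa_c$. Since $A$ is spanned by the elements $\kappa_{a_1}\cdots\kappa_{a_n}1$, we conclude that $X(a,b)=0$.

Let $\QQ$ be the span of the operators $L_a\circ L_b$. We have
\[
[[L_a^2,L_c],L_d]=[L_a,L_d]\circ[L_a,L_c]+L_a\circ[[L_a,L_c],L_d].
\]
The first summand equals $L_{[a,d]}\circ L_{[a,c]}$ because $X=0$, and $[[L_a,L_c],L_d]=-L_{T(a,c)d}$. Therefore
\begin{equation}\label{eq:Q}
[[\QQ,L_c],L_d]\subseteq\QQ.
\end{equation}

The space $\LL:=\{L_x\mid x\in A\}$ is spanned by the operators $L_{a_1}\circ(\cdots(L_{a_n}\circ\Id)\cdots)$. We claim that $q\circ Y$ and $[D,Y]$ belong to $\LL$ for any such operator $Y$, any $q\in\QQ$ and any $D\in[\QQ,L_\m]$. This is clear for $n=0$, and the induction step follows from \eqref{eq:Q} and
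\begin{align*}
q\circ(L_c\circ Y)&=L_c\circ(q\circ Y)+[[q,L_c],Y],\\
[D,L_c\circ Y]&=[D,L_c]\circ Y+L_c\circ[D,Y].
\end{align*}
By the linearized Jordan identity, the multiplication algebra of a Jordan algebra is generated by the multiplications by its generators and by the products of two of them \cite[Chapter 3]{ZSSS82}. Hence $\LL$ is the unital Jordan subalgebra of $\Endo(A)$ generated by the $L_a$. So for any $x\in A$ there is $y$ with $L_x^2=L_y$, and evaluation at $1$ gives $y=x^2$. This is the left alternative law. The same argument in the opposite algebra gives the right one.
\end{proof}

\section{Speciality}\label{sec:speciality}
By a \emph{scalar product} on $\m$ we now mean a bilinear map $\n\times\jj\to\Hom(\n,\jj)$, $(u,j)\mapsto(u|j)$, with the following properties, where $\Gamma$ denotes the span of its values:
\begin{enumerate}
\item[(S1)] $T(u,v)j=(v|j)u-(u|j)v$,
\item[(S2)] $(j|j')=(j'|j)$,
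\item[(S3)] $([a,u]\,|\,j)+(u\,|\,[a,j])=0$,
\item[(S4)] $\gamma[a,u]=[a,\gamma u]$,
\item[(S5)] $(u|\gamma v)=(v|\gamma u)$,
\item[(S6)] $([a,b]\,|\Jac(a,b,c))=0$,
\end{enumerate}
for all $a,b,c\in\m$, $u,v\in\n$, $j,j'\in\jj$ and $\gamma\in\Gamma$. The model is $(u|j)=\la u,j\ra\Id$ on $\M$.

\begin{lemma}\label{lem:product}
If $\z(\m)=0$ then $([x,y]\,|\,j):=\varphi(x,y,j)\vert_\n$ defines a scalar product on $\m$.
\end{lemma}
\begin{proof}
Let $u=[x,y]$ and $v=[z,w]$. By part 2) of Lemma~\ref{lem:basic} and the vanishing of the elements (i),
\begin{equation}\label{eq:welldefined}
\varphi(x,y,j)v=\varphi(x,y,v)j+T(v,j)u=\varphi(z,w,u)j+T(v,j)u.
\end{equation}
The last expression is a linear function of $u$, so the map is well defined. In the same way $(v|j)u=\varphi(z,w,u)j+T(u,j)v$. Subtracting \eqref{eq:welldefined} and using \eqref{eq:bianchi} we get (S1).

By (S1) and part 2) of Lemma~\ref{lem:basic},
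\begin{align*}
(j|j')v-(j'|j)v&=(v|j')j-(v|j)j'+T(v,j)j'-T(v,j')j\\
&=T(j,j')v+T(v,j)j'+T(j',v)j=0,
\end{align*}
which is (S2). Since the elements (ii) vanish, the operators $h(x,y,a,j)$ and $[\rho_a,\varphi(x,y,j)]$ kill $\n$. The second statement is (S4). The first shows that on $\n$
\[
(u\,|\,[a,j])=\varphi(a,j,u)=-\varphi(a,u,j)=-([a,u]\,|\,j),
\]
which is (S3).

By (S4), any $\gamma\in\Gamma$ commutes on $\n$ with the associative algebra generated by the $\rho_a$. This algebra contains $h(x,y,z,w)$ and, for each $t\in\n$, the map $r\mapsto\varphi(x,y,r)t$. Hence $(u|\gamma v)t=\gamma\varphi(x,y,v)t$ and
\[
(u|\gamma v)t-(v|\gamma u)t=\gamma\,h(x,y,z,w)t=h(x,y,z,w)\gamma t=0,
\]
because $\gamma t\in\jj$. This is (S5). Finally, (S6) is \eqref{eq:orth}.
\end{proof}

\begin{lemma}\label{lem:special}
A Malcev algebra that admits a scalar product is special.
\end{lemma}
\begin{proof}
Let $\kk\subseteq\Endo(U(\m))$ be the Lie algebra generated by the $\ad_a$, $a\in\m$. It kills $1$ and preserves $\m$, $\n$ and $\jj$. By \eqref{eq:ops}, $[\theta,\tau_a]=\tau_{\theta a}$ for $\theta\in\kk$, and $\g:=\kk\oplus\tau_\n$ is a Lie algebra. Let $\g$ act on $D:=\jj\oplus\Gamma$ by
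\[
\theta\cdot j:=\theta j,\qquad \theta\cdot\gamma:=0,\qquad \tau_u\cdot j:=-(u|j),\qquad \tau_u\cdot\gamma:=\gamma u.
\]
The brackets $[\theta,\tau_u]$ are respected because of (S3) and (S4), and the brackets $[\tau_u,\tau_v]$ because of (S1) and (S5). So $D$ is a $\g$-module.

Let $W\subseteq U(\m)$ be the $\g$-submodule generated by $\jj$. We need a presentation of $W$. Let $\widetilde W$ be the quotient of the induced module $U(\g)\otimes_{U(\kk)}\jj$ by the submodule generated by the elements $\tau_j\otimes j'-\tau_{j'}\otimes j$. Since $j\circ j'=j'\circ j$, there is a natural surjection $\widetilde W\to W$. Filter $\widetilde W$ by the number of factors $\tau_u$. By the Poincar\'e-Birkhoff-Witt Theorem for $\g$, $\gr\widetilde W$ is a quotient of
\[
\big(S(\n)\otimes\jj\big)\big/S(\n)\{j\otimes j'-j'\otimes j\}.
\]
By the exactness of the Koszul complex, multiplication identifies this module with the ideal $\jj S(\n)$ of $S(\n)\subseteq\gr U(\m)$. Hence $\gr\widetilde W\to\gr U(\m)$ is injective. It follows that $\widetilde W\cong W$ and that $\gr W=\jj S(\n)$. In particular $W\cap(k1+\m)=\jj$.

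By (S2), the identity map of $\jj$ extends to a homomorphism of $\g$-modules $W\to D$. Its kernel $K$ contains the elements \eqref{eq:R} by (S6). Moreover $K\cap(k1+\m)=0$, so the leading terms of the nonzero elements of $K$ lie in $S(\n)$ and have degree at least two.

Let $I$ be the sum of the spaces $\tau_{a_1}\cdots\tau_{a_n}K$ with $n\ge0$ and $a_i\in\m$. It is stable under all $\tau_a$ and $\ad_a$, so it is an ideal, and $U(\m)/I$ is alternative by Theorem~\ref{thm:presentation}. It remains to prove that $I\cap\m=0$.

Choose an ordered basis $(x_i)$ of a complement of $\n$ in $\m$, and write $x^\alpha$ and $\tau^\alpha$ for the ordered monomials in the $x_i$ and in the $\tau_{x_i}$. The commutator of two operators $\tau_a$ lies in $\kk$, and it can be moved to the right and absorbed by $K$. So the factors in $\tau_{a_1}\cdots\tau_{a_n}K$ can be permuted modulo shorter expressions. Since $K$ also absorbs $\tau_\n$, induction on $n$ gives $I=\sum_\alpha\tau^\alpha K$. The monomials $x^\alpha$ form a basis of $S(\m)$ over $S(\n)$. Therefore the terms of highest degree in a sum $\sum\tau^\alpha w_\alpha$, with $w_\alpha\in K$ not all zero, cannot cancel, and their degree is at least two. Thus $I\cap\m=0$.
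\end{proof}

\begin{theorem}\label{thm:main}
For any Malcev algebra $\m$, the algebras $\m/\z(\m)$ and $\m/Z(\m)$ are special. The kernel of the natural map $\m\to A(\m)$ is contained in $\z(\m)$, and hence in the center of $\m$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:central}, $\z(\m)$ is an ideal contained in $Z(\m)$. If $\mathfrak c$ is an ideal containing $\z(\m)$ then $\z(\m/\mathfrak c)$, being the image of $\z(\m)$, is zero. So $\m/\mathfrak c$ is special by Lemmas~\ref{lem:product} and~\ref{lem:special}. The last assertion follows from the universal property of $A(\m)$.
\end{proof}

\begin{theorem}\label{thm:classes}
A Malcev algebra $\m$ is special in each of the following cases:
\begin{enumerate}
\item[1)] $Z(\m)=0$;
\item[2)] $\m$ is the square of some Malcev algebra, in particular if $\m=[\m,\m]$;
\item[3)] $\m$ is nilpotent of class at most six, that is, all products of seven elements vanish;
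\item[4)] $\m$ satisfies the identities of degree five of $\M$.
\end{enumerate}
\end{theorem}
\begin{proof}
In each case $\z(\m)=0$. For 1) and 2) this is Theorem~\ref{thm:central}, and for 3) and 4) it is clear from the definition.
\end{proof}

\section{Optimality}
Our example is obtained by gluing $\M$ to an algebra of a very different kind. Let $V$ be a vector space with basis $x_1,\dots,x_8$, and let $\omega\mapsto\bar\omega$ be the anti-automorphism of $\bigwedge V$ that extends $-\Id_V$. Define $\la\omega,\omega'\ra$ as the coefficient of $x_1\wedge\dots\wedge x_8$ in $\bar\omega\wedge\omega'$. This form is symmetric and nondegenerate, and left multiplication by any $x\in V$ is skew-adjoint. On $\e:=V\oplus\bigwedge V\oplus V^*$ consider the product
\[
[(x,\omega,\xi),(x',\omega',\xi')]:=\big(0,\ x\wedge\omega'-x'\wedge\omega,\ y\mapsto\la y\wedge\omega,\omega'\ra\big).
\]

\begin{lemma}\label{lem:e}
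The algebra $\e$ is a special metric Malcev algebra.
\end{lemma}
\begin{proof}
The algebra $\e$ is metric for the form $\xi(x')+\xi'(x)+\la\omega,\omega'\ra$. Use the subscripts $0$ and $1$ for the components in $V$ and $\bigwedge V$, and let $\eta:=[x,y]_1=x_0\wedge y_1-y_0\wedge x_1$. Products have no component in $V$, so the left-hand side of \eqref{eq:metric} is
\[
\la-c_0\wedge\eta+2y_0\wedge x_0\wedge c_1,\ \eta\ra.
\]
This vanishes by skew-adjointness, since $x_0\wedge y_0\wedge\eta=0$. Thus $\e$ is a Malcev algebra. Products of three elements of $[\e,\e]$ are zero, so the zero map satisfies (S1)--(S6) and Lemma~\ref{lem:special} applies.
\end{proof}

\begin{theorem}
There is a finite-dimensional nilpotent Malcev algebra of class seven that is a homomorphic image of a special algebra but is not special.
\end{theorem}
\begin{proof}
Let $F$ be the free algebra on $p_1,p_2,p_3,p_4,a,b,c,d,e$ in the variety generated by $\M$ and $\e$. It embeds into a product of copies of these two algebras, so it is special. Let $\m$ be the quotient of $F$ by the ideal generated by the products of eight elements, by
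\begin{equation}\label{eq:three}
[a,p_2],\qquad [p_1,b],\qquad \Jac(p_1,p_2,c),
\end{equation}
and by
\[
\delta:=\Jac(a,b,c)+\Jac(p_1,p_2,d)+\Jac(p_3,p_4,e).
\]
Put $u=[p_1,p_2]$, $v=[p_3,p_4]$, $j=\Jac(p_3,p_4,e)$ and $z=T(u,v)j$. We will prove that $z$, which has degree seven, vanishes in $A(\m)$ but not in $\m$.

In $A(\m)$, the linearization of \eqref{eq:R} gives
\[
u\circ\Jac(a,b,c)+[a,b]\circ\Jac(p_1,p_2,c)+[p_1,b]\circ\Jac(a,p_2,c)+[a,p_2]\circ\Jac(p_1,b,c)=0,
\]
so $u\circ\Jac(a,b,c)=0$. Since $u\circ\Jac(p_1,p_2,d)=0$ and $\delta=0$, we get $u\circ j=0$. We also have $v\circ j=0$. Hence $z=-[\tau_u,\tau_v]j=0$ in $A(\m)$.

Assume that $z=0$ in $\m$. Grade $F$ by $\mathbb Z^7$, giving independent degrees to $p_1,\dots,p_4,a,b,c$ and choosing the degrees of $d$ and $e$ so that $\delta$ is homogeneous. Then $\deg z=\deg\delta+\sum\deg p_i$, and the only monomials of degree $\sum\deg p_i$ are the multilinear monomials in $p_1,\dots,p_4$. Therefore in $F$ we have
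\begin{equation}\label{eq:zf}
z=f(\delta,p_1,p_2,p_3,p_4)+r,
\end{equation}
where $f\in P_5$ and $r$ lies in the ideal generated by \eqref{eq:three}. Define $f^*\in P_5$ by
\[
\la f(y,y_1,\dots,y_4),y_5\ra=\la y,f^*(y_1,\dots,y_5)\ra.
\]

We first evaluate \eqref{eq:zf} in $\M$ with $a=b=c=0$. Then $r=0$. Since $\Jac(x,y,\M)$ is orthogonal to $[x,y]$, we obtain
\[
f(\delta,p_1,\dots,p_4)=\la v,j\ra u-\la u,j\ra v=-\la u,\delta\ra v.
\]
If $x,y$ span a nondegenerate plane then $\Jac(x,y,\M)$ is the orthogonal complement of the span of $x,y,[x,y]$. For the pairs $(e_1,e_2)$ and $(e_4,e_1+[e_2,e_4])$ these three-dimensional spaces meet trivially. So for $p_1,\dots,p_4$ in a nonempty Zariski open set, $\delta$ runs over the whole of $\M$ as $d$ and $e$ vary. It follows that
\[
f^*(y_1,\dots,y_5)=-\varphi(y_3,y_4,y_5)[y_1,y_2]\quad\text{on }\M.
\]
By Lemma~\ref{lem:skew}, $\Alt f^*$ is a nonzero multiple of $\Alt(\rho_{y_1}\cdots\rho_{y_4}y_5)$.

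We now evaluate \eqref{eq:zf} in $\e$. Elements of the form $g_i=(x_i,\mu_ix_i,0)$, $\mu_i\in k$, satisfy
\[
[g_i,g_l]=(\mu_i+\mu_l)\,x_i\wedge x_l,\qquad \Jac(g_i,g_l,g_m)=-2(\mu_i+\mu_l+\mu_m)\,x_i\wedge x_l\wedge x_m.
\]
Take $\mu_1=\dots=\mu_5=1$, $\mu_6=\mu_7=-1$ and $\mu_8=-2$, and substitute $p_i=g_i$, $a=g_6$, $b=g_7$, $c=g_8$ and $d=e=0$. Then $z$ and the elements \eqref{eq:three} vanish, while $\delta=8\,x_6\wedge x_7\wedge x_8$. Thus \eqref{eq:zf} gives $\la\delta,f^*(g_1,\dots,g_5)\ra=0$. On the other hand,
\[
\rho_{g_{\pi(1)}}\cdots\rho_{g_{\pi(4)}}g_{\pi(5)}=2\sgn(\pi)\,x_1\wedge\dots\wedge x_5\qquad(\pi\in S_5),
\]
and the multilinear monomials of any other shape vanish at $g_1,\dots,g_5$. Hence $f^*(g_1,\dots,g_5)=\frac1{120}(\Alt f^*)(g_1,\dots,g_5)$ is a nonzero multiple of $x_1\wedge\dots\wedge x_5$, which is not orthogonal to $\delta$. This contradiction shows that $z\ne0$ in $\m$.
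\end{proof}

\end{document}
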